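\documentclass{amsart}
\usepackage{amssymb,amscd}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{Rmk}{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\J}{\mathcal J}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ct}{\mathrm{ct}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\LG}{\mathrm{LG}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\pr}{\mathrm{pr}}

\title[On the class of the Jacobian locus]{On the class of the Jacobian locus in the moduli space of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $g=6$ and every $g\geq 8$, we show that the class of the Jacobian locus in the rational cohomology of $\A_g$ is not a polynomial in the Chern classes of the Hodge bundle. Equivalently, it does not come from the compact dual of Siegel space. The class is known to be such a polynomial for $g\leq 5$, so only genus seven remains undecided. The obstruction is a period of a cusp form of weight $2g$.
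\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the cohomology class of the locus of Jacobians. We begin with notation. Throughout, $\A_g$ is the moduli stack of complex principally polarized abelian varieties of dimension $g$, with universal family $\X_g$, and $\lambda_i$ is the $i$th Chern class of the Hodge bundle. Cohomology and Chow groups have rational coefficients. We write $t\colon\M^{\ct}_{g,k}\to\A_g$ for the Torelli map on $k$--pointed curves of compact type. It is proper, and the \emph{Torelli class} is
$$[\J_g]=t_*[\M_g^{\ct}]\in H^{(g-2)(g-3)}(\A_g).$$
A class is \emph{tautological} if it is a polynomial in the $\lambda_i$. These are exactly the classes that come, through Matsushima's map, from the compact dual of Siegel space, the Lagrangian Grassmannian $\LG_g$.

In low genus the Torelli class is tautological. For $g=4$ the Jacobian locus is the divisor of Schottky's modular form, and for $g\leq5$ every algebraic class on $\A_g$ is tautological in cohomology \cite[Proposition 7]{COP}. Whether this continues is a harder matter. Faber \cite{Fa2} computed, for $g\leq7$, what the polynomial would have to be. Canning, Molcho, Oprea and Pandharipande defined the tautological part of an arbitrary cycle, and asked when $[\J_g]$ differs from its tautological part \cite[Question C]{CMOP}; see \cite{C+} for recent work on this class. The product locus $\A_1\times\A_{g-1}$ has been shown to be nontautological for $g=6$ \cite{COP}, and for $g=12$ and even $g\geq16$ \cite{IL}. For the Torelli class we know of no earlier answer in any genus $g\geq6$, even in the Chow ring.

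Our first result is a necessary condition for $[\J_g]$ to be tautological. Put $h=g-2$. For integers $x,y$, let $\DR(x,y)$ be the pullback of the zero section of $\X_h$ under the Abel--Jacobi map
$$\M^{\ct}_{h,4}\to\X_h,\qquad (C,p_1,p_1',p_2,p_2')\mapsto x(p_1-p_1')+y(p_2-p_2').$$
This double ramification cycle is a form (a homogeneous polynomial) of degree $2h$ in $x,y$. We call a form $F(x,y)$ \emph{triply symmetric} if it is invariant under all permutations of $x$, $y$ and $z=-x-y$.

\begin{Thm}\label{T1}
Let $g\geq4$ and $h=g-2$. If $[\J_g]$ is tautological, then there is a triply symmetric form $F$ of degree $2g-2$, with coefficients in $H^*(\A_h)$, such that
$$xy\cdot t_*\DR(x,y)=F(x,y)-F(x,-y).$$
\end{Thm}

One step of the proof resembles an argument of Lafont and Schmidt \cite{LS}. They use the fact that Matsushima's map commutes with restriction to a totally geodesic subspace, so that such restrictions can be computed on the compact duals. We restrict to a subspace at infinity, the boundary component $\A_{g-2}$. Over it, a class from $\LG_g$ restricts to a class from $\LG_{g-2}$, while the Torelli class produces a double ramification cycle. Our second result is that the resulting condition fails whenever $\mathrm{SL}_2(\mathbb Z)$ has a nonzero cusp form of weight $2g$.

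\begin{Thm}\label{T2}
If $g=6$ or $g\geq8$, then $[\J_g]$ is not tautological in $H^*(\A_g)$. In particular, it is not tautological in the Chow ring of $\A_g$.
\end{Thm}

It follows that the solution of the Schottky problem in genus four has no direct analogue in these genera, even with vector valued modular forms.

\begin{Cor}\label{C3}
Let $g=6$ or $g\geq8$, and let $\mathcal V$ be the vector bundle on $\A_g$ associated with the Hodge bundle by an algebraic representation of $\GL_g$. If the rank of $\mathcal V$ equals the codimension $\binom{g-2}2$ of the Jacobian locus, then this locus is not the zero set of a section of $\mathcal V$.
\end{Cor}

Theorem \ref{T1} is proved in Section 3. Section 4 contains the proofs of Theorem \ref{T2} and Corollary \ref{C3}, followed by an example. Section 5 lists some questions, among them the case $g=7$, which we do not settle.

\section{Background}

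Here we collect the known results on which the proofs rest.

\subsection{Matsushima's map}

The real cohomology of $\LG_g$ is identified with the algebra of $\mathrm{Sp}_{2g}(\mathbb R)$--invariant differential forms on Siegel space. These forms descend to $\A_g$, which defines Matsushima's map \cite{Mat}. The Chern classes of the universal subbundle generate $H^*(\LG_g)$, and with a suitable normalization they are sent to the $\lambda_i$. Thus the image is the tautological ring. The Hodge bundle extends to every toroidal compactification, and Matsushima's map lifts to the cohomology of the compactification by the same rule \cite{vdG}.

\subsection{Degenerations of torus rank two}

Let $\Lambda=\mathbb Z^2$, with basis $a_1,a_2$ and dual basis $\xi_1,\xi_2$. Put $Y=\mathrm{Hom}(\Lambda,\X_h)$, the fibre square of $\X_h$, with projection $\pi\colon Y\to\A_h$. Each $v\in\Lambda$ gives an evaluation map $\mathrm{ev}_v\colon Y\to\X_h$. In the space of symmetric bilinear forms on $\Lambda_{\mathbb R}$, consider the cones
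$$e=\langle\xi_1^2,\xi_2^2\rangle,\qquad \sigma_\pm=\langle\xi_1^2,\xi_2^2,(\xi_1\pm\xi_2)^2\rangle .$$
The \emph{Farey fan} consists of the faces of the $\GL(\Lambda)$--translates of $\sigma_+$. Its cones are regular, and $\sigma_\pm$ are the only three-dimensional cones containing $e$. We identify a ray with its primitive generator.

Let $\A_g'$ be the open part of the second Voronoi compactification over which the semiabelian variety has torus rank at most two. It is smooth, and $D=\A_g'\setminus\A_g$ is a normal crossings divisor. The following description is part of the construction of toroidal compactifications \cite[Chapter III]{AMRT}, \cite[Chapter IV]{FC}.

\begin{Thm}\label{tor}
There is a torsor over $Y$ under the torus with character group $\Sym^2\Lambda$, in which the character $vv'$ corresponds, up to a sign convention, to the pullback of the Poincar\'e bundle by $(\mathrm{ev}_v,\mathrm{ev}_{v'})$. Let $\Xi\to Y$ be the torus embedding defined by the Farey fan, with divisors $D_u$ for the rays $u$ and closed strata $Z_\sigma$ for the cones $\sigma$. The group $\GL(\Lambda)$ acts on $\Xi$ and $Y$ over $\A_h$.

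The union of the $Z_\sigma$ with $\dim\sigma\geq2$ has an invariant analytic neighbourhood $\mathcal U$, with a $\GL(\Lambda)$--invariant \'etale map $\mathcal U\to\A_g'$ under which $D$ pulls back to $\bigcup D_u$. These strata map algebraically onto the locus of torus rank two. Over a point of such a stratum, the semiabelian variety is the extension, classified by the image point in $Y$, of an abelian variety by the torus with character group $\Lambda$.
\end{Thm}

In particular $Z_\sigma\cong Y$ when $\dim\sigma=3$, and $\varpi\colon Z_e\to Y$ is a $\mathbb P^1$--bundle with two sections $Z_\pm=Z_{\sigma_\pm}$. The first Chern classes of the torsor give a linear map $\eta\colon\Sym^2\Lambda_\Q\to H^2(Y)$, whose sign we choose so that the toric relations read
\begin{equation}\label{lin}
\sum_u m(u)[D_u]=\eta(m),\qquad m\in\Sym^2\Lambda .
\end{equation}
The zero section of $\X_h$ has class $\theta^h/h!$, where $\theta$ is the symmetric theta class trivialized along that section \cite{DM,Hain}. Its pullback $\zeta(v)=\mathrm{ev}_v^*(\theta^h/h!)$ is therefore a form of degree $2h$ in $v$. The Poincar\'e bundle is trivial when one of its arguments is zero, so
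\begin{equation}\label{kill}
\eta(vv')\,\zeta(v)=0\qquad\text{for all }v,v'\in\Lambda .
\end{equation}

By a theorem of Mumford and Namikawa \cite{Nam,Al}, the Torelli map extends to a morphism from $\Mb_g$ to the second Voronoi compactification, and the semiabelian variety pulls back to the generalized Jacobian. The preimage $\M_g'$ of $\A_g'$ consists of the curves whose dual graph has first Betti number at most two.

\subsection{Classes supported on the boundary}

We need the following consequence of mixed Hodge theory.

\begin{Thm}[Deligne {\cite[Corollaire 8.2.8]{De}}]\label{del}
Let $M$ be a smooth projective variety, $D\subset M$ a closed subvariety, and $\widetilde D\to D$ a resolution. The kernel of $H^*(M)\to H^*(M\setminus D)$ is the image of the Gysin map from $H^*(\widetilde D)$.
\end{Thm}

For \emph{algebraic} classes the statement remains true when $M$ is only quasiprojective: extend the class to a smooth compactification, apply the theorem, and restrict back. It also applies to algebraic classes on our moduli stacks, by pulling back to a level cover and pushing forward again.

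\begin{Lem}\label{phi}
There is a linear functional $\varphi\colon H^*(\A_h)\to\Q$ such that
$$\varphi(t_*\alpha)=\int_{\Mb_{h,4}}\overline\alpha\,\lambda_h\lambda_{h-1}\lambda_1^2$$
for every cycle $\alpha$ on $\M^{\ct}_{h,4}$ and every extension $\overline\alpha$ to $\Mb_{h,4}$.
\end{Lem}

\begin{proof}
By \cite[Theorem 3]{CMOP}, $\lambda_h$ vanishes on the boundary of every toroidal compactification of $\A_h$. Hence extending a cycle and integrating it against $\lambda_h\lambda_{h-1}\lambda_1^2$ defines a functional on the Chow group of $\A_h$, independent of the compactification. Using the second Voronoi compactification gives the displayed formula. Using a smooth projective one, Theorem \ref{del} shows that the functional kills homologically trivial cycles. It therefore descends to a subspace of $H^*(\A_h)$, and we extend it linearly.
\end{proof}

\subsection{Hodge integrals}

The class $\lambda_h\lambda_{h-1}$ vanishes on the boundary of $\Mb_h$, so integration against it defines a functional $\varepsilon$ on cycles of codimension $h-2$ in $\M_h$ \cite{Fa1}. Its values were conjectured by Faber; for proofs see \cite{GP,Giv} or \cite{BS}.

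\begin{Thm}\label{faber}
For $h\geq2$ there is a constant $N_h>0$ such that, whenever $k_i\geq1$ and $k_1+\dots+k_\ell=h-2+\ell$,
$$\int_{\Mb_{h,\ell}}\lambda_h\lambda_{h-1}\psi_1^{k_1}\cdots\psi_\ell^{k_\ell}=N_h\frac{(2h-3+\ell)!}{\prod_i(2k_i-1)!!}.$$
\end{Thm}

The standard expression of $\kappa$--monomials as pushforwards of $\psi$--monomials \cite{KMZ} turns this into the following. If $j_i\geq1$ and $\sum(j_i-1)=h-2$, then
\begin{equation}\label{kap}
\varepsilon(\kappa_{j_1-1}\cdots\kappa_{j_m-1})=N_h\sum_{\mathcal Q}(2h-3+|\mathcal Q|)!\prod_{Q\in\mathcal Q}\frac{(-1)^{|Q|-1}}{(2k_Q-1)!!},
\end{equation}
where $\mathcal Q$ runs over the set partitions of $\{1,\dots,m\}$ and $k_Q=1-|Q|+\sum_{i\in Q}j_i$.

Let $\pr\colon\mathcal C^m\to\M_h$ be the $m$--fold fibre power of the universal curve, with cotangent classes $K_i$ and diagonals $\Delta_{ij}$. For weights $a=(a_1,\dots,a_m)$ of sum zero, the Abel--Jacobi map $\sum a_ip_i$ pulls $\theta$ back to \cite{Hain}
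$$\theta_a=\frac12\sum_ia_i^2K_i-\sum_{i<j}a_ia_j\Delta_{ij}.$$
Since $12\lambda_1=\kappa_1$ on $\M_h$, Lemma \ref{phi} gives
\begin{equation}\label{P}
144\,\varphi\big(t_*\DR(x,y)\big)=P(x,y):=\varepsilon\big(\kappa_1^2\cdot\pr_*(\theta_{(x,-x,y,-y)}^h/h!)\big).
\end{equation}

\section{Detecting nontautological classes}

We now prove Theorem \ref{T1} by restricting classes to the stratum $Z_e$.

\begin{proof}[Proof of Theorem \ref{T1}]
For $\beta\in H^*(\A_g')$ and $v=xa_1+ya_2$, define
$$I_\beta(x,y)=\pi_*\big(\varpi_*(\beta|_{Z_e})\cdot\zeta(v)\big)\in H^*(\A_h).$$
This is linear in $\beta$, and is a form of degree $2h$ in $x,y$. We evaluate it on three kinds of classes.

\smallskip
\emph{Classes from the compact dual.} By Theorem \ref{tor}, the Hodge bundle on $Z_e$ is an extension of a trivial bundle of rank two by the Hodge bundle of $\A_h$. The same holds for the universal subbundle along the standard embedding $\LG_h\subset\LG_g$. So the Matsushima maps fit into a commutative diagram
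$$\begin{CD}
H^*(Z_e) @<<< H^*(\A_g')\\
@AAA @AAA\\
H^*(\LG_h) @<<< H^*(\LG_g)
\end{CD}$$
whose left arrow factors through $H^*(\A_h)$. As $\varpi_*\varpi^*=0$, we get
\begin{equation}\label{one}
I_\beta=0\quad\text{if $\beta$ is a polynomial in the $\lambda_i$.}
\end{equation}

\smallskip
\emph{Classes from the boundary.} Let $\nu\colon\widetilde D\to\A_g'$ be the normalization of $D$, and suppose that $\beta=\nu_*\gamma$. We claim that there is a triply symmetric form $F$ of degree $2h+2$ with
\begin{equation}\label{two}
xy\,I_\beta(x,y)=F(x,y)-F(x,-y).
\end{equation}
The pullback of $\widetilde D$ to $\mathcal U$ is the disjoint union of the $D_u\cap\mathcal U$. So $\gamma$ gives classes $\gamma_u\in H^*(D_u\cap\mathcal U)$, which are permuted by $\GL(\Lambda)$.

To $m\in\Sym^2\Lambda_\Q$ attach a quadratic form $\widehat m$ on $\Lambda$, by extending linearly the rule $\widehat{ab}(v)=\det(v,a)\det(v,b)$. This assignment is $\GL(\Lambda)$--equivariant, and it sends $a_1^2$, $a_1a_2$, $a_2^2$ to $y^2$, $-xy$, $x^2$. For $v\neq0$ the kernel of $m\mapsto\widehat m(v)$ is $v\cdot\Lambda_\Q$. By \eqref{kill}, there is thus a class $\omega_v\in H^*(Y)$ with
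\begin{equation}\label{om}
\eta(m)\,\zeta(v)=\widehat m(v)\,\omega_v\qquad\text{for all }m.
\end{equation}

For a three-dimensional cone $\sigma$, let $\{m_{\sigma,u}\}$ be the basis of $\Sym^2\Lambda$ dual to the three rays $u$ of $\sigma$, and set
$$F_\sigma(v)=\sum_{u}\widehat m_{\sigma,u}(v)\;\pi_*\big(\gamma_u|_{Z_\sigma}\cdot\zeta(v)\big).$$
This is a form of degree $2h+2$, and $F_{A\sigma}(Av)=F_\sigma(v)$ for $A\in\GL(\Lambda)$. The stabilizer of $\sigma_+$ realizes every permutation of $x,y,z$, so $F_{\sigma_+}$ is triply symmetric. The reflection $y\mapsto-y$ exchanges $\sigma_+$ and $\sigma_-$, so $F_{\sigma_-}(x,y)=F_{\sigma_+}(x,-y)$.

It remains to compare $F_{\sigma_+}-F_{\sigma_-}$ with $I_\beta$. Fix $v\neq0$. Write $D_1,D_2,D_\pm$ for the divisors of the rays $\xi_1^2,\xi_2^2,(\xi_1\pm\xi_2)^2$, and $\gamma_1,\gamma_2,\gamma_\pm$ for their classes. For $i=1,2$ put
$$G_\pm=\pi_*\big(\gamma_\pm|_{Z_\pm}\zeta(v)\big),\quad G^i_\pm=\pi_*\big(\gamma_i|_{Z_\pm}\zeta(v)\big),\quad H^i=\pi_*\big(\varpi_*(\gamma_i|_{Z_e})\,\omega_v\big).$$
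The basis dual to the rays of $\sigma_\pm$ is $a_1^2\mp a_1a_2$, $a_2^2\mp a_1a_2$, $\pm a_1a_2$. Hence
$$F_{\sigma_\pm}(v)=(y^2\pm xy)G^1_\pm+(x^2\pm xy)G^2_\pm\mp xy\,G_\pm .$$
The stratum $Z_e$ lies in $D_1$ and $D_2$, meets $D_\pm$ transversally in $Z_\pm$, and misses all other $D_u$. On $Z_e$, the relations \eqref{lin} become
$$[Z_+]-[Z_-]=\eta(a_1a_2),\qquad [D_i]=\eta(a_i^2)-[Z_+]-[Z_-].$$
By \eqref{om}, the first relation gives $G^i_+-G^i_-=-xy\,H^i$. Next, $\beta|_{Z_e}$ is the sum of $\gamma_1[D_1]+\gamma_2[D_2]$ and the pushforwards of the $\gamma_\pm|_{Z_\pm}$. So the second relation gives
$$I_\beta(x,y)=G_++G_-+y^2H^1+x^2H^2-\sum_{i=1,2}(G^i_++G^i_-).$$
Comparing these formulas, we find $F_{\sigma_+}(v)-F_{\sigma_-}(v)=-xy\,I_\beta(x,y)$. This proves \eqref{two}, with $F=-F_{\sigma_+}$.

\smallskip
\emph{The Torelli class.} Let $\beta=t_*[\M_g']$. The map $Z_e\to\A_g'$ is unramified of codimension two, so each component $W$ of $Z_e\times_{\A_g'}\M_g'$ has dimension at least $3g-5$. On the other hand, $W$ is unramified over the locus of curves whose dual graph has first Betti number two. That locus is the image of $\M^{\ct}_{h,4}$ under the gluing of $p_i$ to $p_i'$, so it is irreducible of dimension $3g-5$. The intersection is therefore proper, and $\beta|_{Z_e}$ is a combination, with positive coefficients, of the images of the components $W$.

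A general point of $W$ is an irreducible curve with two nodes, together with an identification of the first homology of its dual graph with $\Lambda$. By the Picard--Lefschetz formula, the monodromy cone of the curve is spanned by the squares of the two linear forms dual to the loops. This cone is $e$ exactly when $a_1,a_2$ are the two loops, with some order and orientation. Such a choice labels the four branch points on the normalization, and the extension class of the generalized Jacobian is then $a_i\mapsto p_i-p_i'$. So there is at least one component $W$, and each one pushes forward to a positive multiple of the image of $[\M^{\ct}_{h,4}]$ under
$$(p_1-p_1',\,p_2-p_2')\colon\M^{\ct}_{h,4}\to Y.$$
This map pulls $\zeta(v)$ back to $\DR(x,y)$. By the projection formula,
\begin{equation}\label{three}
I_\beta(x,y)=c\cdot t_*\DR(x,y)\qquad\text{for a constant }c>0.
\end{equation}

\smallskip
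Now assume that $[\J_g]=T(\lambda_1,\dots,\lambda_g)$ for some polynomial $T$. The algebraic class $t_*[\M_g']-T(\lambda_1,\dots,\lambda_g)$ on $\A_g'$ vanishes on $\A_g$. By Theorem \ref{del}, it has the form $\nu_*\gamma$. The theorem follows from \eqref{one}, \eqref{two} and \eqref{three}.
\end{proof}

\begin{Rmk}
The forms $F_\sigma$ amount to a trivialization of a cocycle of $\GL_2(\mathbb Z)$ with values in binary forms of degree $2g-2$. Detecting classes on a locally symmetric space through the cohomology of the arithmetic groups at its boundary is familiar from the theory of Eisenstein cohomology \cite{Har}.
\end{Rmk}

\section{Periods of double ramification cycles}

In this section we compute the polynomial $P$ of \eqref{P}, and show that it violates the condition of Theorem \ref{T1}.

Extend the double factorial to negative odd integers by $(2k+1)!!=(2k+1)(2k-1)!!$, and for $r\in\mathbb Z$ put
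$$C_r(a)=\sum_{k\geq0}\frac{a^{2k}}{2^k\,k!\,(2k+2r-1)!!}.$$
We will use the values $C_2(0)=1/3$ and $C_3(0)=1/15$, and the identities
$$C_{-1}=a\sinh a-\cosh a,\quad C_0=\cosh a,\quad C_1=\frac{\sinh a}a,\quad C_2=\frac{a\cosh a-\sinh a}{a^3}.$$
The symbol $[\,\cdot\,]_n$ denotes the homogeneous part of degree $n$. The next lemma uses a graph expansion of the powers of $\theta_a$, of the kind found in \cite{RW}.

\begin{Lem}\label{graph}
Let $d_i\geq0$ with $d_1+\dots+d_m=m-2$. For $U\subset\{1,\dots,m\}$, let $a_U$ and $d_U$ be the sums of the $a_i$ and $d_i$ over $U$. Then
$$\varepsilon\,\pr_*\Big(\frac{\theta_a^h}{h!}\prod_iK_i^{d_i}\Big)=N_h\sum_{\mathcal P}(2h-3+|\mathcal P|)!\,\Big[\prod_{U\in\mathcal P}(-1)^{|U|-1}C_{1-|U|+d_U}(a_U)\Big]_{2h},$$
where $\mathcal P$ runs over the set partitions of $\{1,\dots,m\}$.
\end{Lem}

\begin{proof}
We first check that \eqref{kap} holds for all $j_i\geq0$, with $\kappa_{-1}=0$. Suppose $j_m=0$, and fix a partition of $\{1,\dots,m-1\}$ into $\ell$ blocks $Q$. Then $\sum_Q(2k_Q-1)=2h-2+\ell$. The element $m$ either forms a block by itself, or joins a block $Q$, which lowers $k_Q$ by one and changes the sign. Up to a common factor, these choices contribute
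$$(2h-2+\ell)!-(2h-3+\ell)!\sum_Q(2k_Q-1)=0.$$
So both sides of \eqref{kap} vanish.

Since $\Delta_{ij}^2=-K_i\Delta_{ij}$, we have
$$\exp(-a_ia_j\Delta_{ij})=1+\Delta_{ij}\,\frac{e^{a_ia_jK_i}-1}{-K_i}.$$
The product over $i<j$ is a sum over graphs on $\{1,\dots,m\}$. For a connected graph with vertex set $T$ and $E$ edges, the product of the $\Delta_{ij}$ is the small diagonal of $T$ times $(-K)^{E-|T|+1}$. Hence
$$\pr_*\Big(e^{\theta_a}\prod_iK_i^{d_i}\Big)=\sum_{\mathcal T}\prod_{T\in\mathcal T}\kappa(f_T).$$
Here $\mathcal T$ runs over set partitions, $\kappa$ is the linear map $K^j\mapsto\kappa_{j-1}$, and $f_T$ is the power series
$$f_T=(-K)^{1-|T|}\prod_{i\in T}K^{d_i}e^{a_i^2K/2}\sum_{G}\prod_{ij\in G}(e^{a_ia_jK}-1),$$
with $G$ running over the connected graphs on $T$.

Now apply \eqref{kap} to the part of degree $2h$ in $a$. It groups the blocks $T$ into larger blocks $U$. A union $U$ of $q$ blocks receives the Laurent series $(-K)^{1-q}\prod f_T$, in which $K^k$ is then replaced by $1/(2k-1)!!$. Summing over all decompositions of $U$ into blocks $T$ amounts to summing over all graphs on $U$, and gives
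$$(-K)^{1-|U|}K^{d_U}e^{a_U^2K/2}.$$
The replacement turns this into $(-1)^{|U|-1}C_{1-|U|+d_U}(a_U)$.
\end{proof}

\begin{Prop}\label{comp}
Let $h\geq4$, and put $n=2h$ and $\gamma_n=(3n^2+17n+26)/12$. Then
$$P(x,y)=\frac{2^{n+1}N_h}{n+1}\sum_{\substack{2\leq j\leq n-2\\ j\text{ even}}}c_j\,x^{n-j}y^j,$$
where
$$c_j=\binom{n+4}{j+2}-(n+3)\binom{n+2}{j+1}+\gamma_n\binom nj-1.$$
\end{Prop}

\begin{proof}
When $y=0$, the class $\theta_{(x,-x,y,-y)}$ is pulled back from $\mathcal C^2$, so $P(x,0)=0$. Likewise $P(0,y)=0$. We may therefore discard terms that depend on only one of $x,y$.

Since $\kappa_1$ is the pushforward of $K^2$, we apply Lemma \ref{graph} with
$$a=(x,-x,y,-y,0,0),\qquad d=(0,0,0,0,2,2).$$
Introduce a variable $s$ with $s^3=0$, and put
$$\widetilde C_r=C_r-sC_{r+1}+\tfrac12s^2C_{r+2},\qquad \rho=1-\tfrac13s+\tfrac1{30}s^2.$$
Fix a partition of the first four points into $\ell$ blocks $U$, and let $k=n-2+\ell$. The last two points either join these blocks or form new ones. The sum over all such choices is $2(k-1)!\,N_h$ times the coefficient of $s^2$ in
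$$\Big[\rho^{-k}\prod_U(-1)^{|U|-1}\widetilde C_{1-|U|}(a_U)\Big]_n .$$
Indeed, $\widetilde C_r$ records the points that join a block, while $\rho^{-k}=1+\frac k3s+\big(\frac{k(k+1)}9-\frac k{15}\big)\frac{s^2}2$ records the new blocks.

Only seven partitions of the four points involve both $x$ and $y$. One consists of singletons, four have one pair of weight $\pm x\pm y$, and two have two such pairs. So, up to discarded terms, $P$ is $2(n-1)!\,N_h$ times the coefficient of $s^2$ in $[\Theta]_n$, where
\begin{multline*}
\Theta=n(n+1)\rho^{-n-2}\,\widetilde C_0(x)^2\widetilde C_0(y)^2\\
+\sum_\pm\Big(-2n\rho^{-n-1}\,\widetilde C_0(x)\widetilde C_0(y)\widetilde C_{-1}(x\pm y)+\rho^{-n}\,\widetilde C_{-1}(x\pm y)^2\Big).
\end{multline*}

We now expand in exponentials. We have
$$2\widetilde C_0(a)=e^a\alpha(a)+e^{-a}\alpha(-a),\qquad 2\widetilde C_{-1}(a)=e^a\beta(a)+e^{-a}\beta(-a),$$
where
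$$\alpha(a)=\exp\Big(-\frac sa-\frac{s^2}{2a^3}\Big),\qquad \beta(a)=a-1-s+\frac{s^2}{2a}.$$
Terms without an exponential factor have degree at most two, and do not contribute to $[\Theta]_n$. Put $w=x+y$. What remains of the $s^2$--coefficient of $16\,\Theta$ is the sum, over the four substitutions $(\pm x,\pm y)$, of
\begin{equation}\label{RS}
e^{2w}R+e^{2x}S(x,y)+e^{2y}S(y,x).
\end{equation}
Here $S(x,y)$ is the $s^2$--coefficient of $-4n\rho^{-n-1}\alpha(x)\alpha(-y)\beta(w)$, and $R$ is that of
$$n(n+1)\rho^{-n-2}\alpha(x)^2\alpha(y)^2-4n\rho^{-n-1}\alpha(x)\alpha(y)\beta(w)+4\rho^{-n}\beta(w)^2 .$$

To evaluate $R$, put $q_i=x^{-i}+y^{-i}$. Since $\rho^{-1}=\exp(s/3+s^2/45)$, we have $\rho^{-n-\mu}\alpha(x)^\mu\alpha(y)^\mu=1+A_\mu s+B_\mu s^2$, with
$$A_\mu=\frac{n+\mu}3-\mu q_1,\qquad B_\mu=\frac{A_\mu^2}2+\frac{n+\mu}{45}-\frac{\mu q_3}2 .$$
Therefore
\begin{multline*}
R=n(n+1)B_2-4n\Big((w-1)B_1-A_1+\frac1{2w}\Big)\\+4\Big((w-1)^2B_0-2(w-1)A_0+2-\frac1w\Big).
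\end{multline*}
A homogeneous term of degree $j$ in $R$ enters $[e^{2w}R]_n$ with the factor $(2w)^{n-j}/(n-j)!$. Write $b_k=k^2/18+k/45$. After division by $(2w)^n/n!$, the three summands of $R$ contribute the following multiples of $1$, $wq_1$, $w^2q_1^2$ and $w^3q_3$.
$$\renewcommand{\arraystretch}{1.5}
\begin{array}{c|c|c|c}
1&wq_1&w^2q_1^2&w^3q_3\\ \hline
n(n+1)b_{n+2}&-\frac{4n(n+2)}3&\frac{8n}{n+2}&-\frac{8n}{(n+2)(n+3)}\\
-2n(n-2)b_{n+1}+\frac{4n(n+1)}3-\frac{4n}{n+1}&\frac{4n(n-1)}3-\frac{8n}{n+1}&-\frac{4n^2}{(n+1)(n+2)}&\frac{8n}{(n+2)(n+3)}\\
(n-1)(n-4)b_n-\frac{4n(n-2)}3+\frac{8n}{n+1}&0&0&0
\end{array}$$
The terms containing $b_n,b_{n+1},b_{n+2}$ add up to $n^2+2n/3$. Summing the columns and using $wq_1=w^2/xy$, we obtain
$$[e^{2w}R]_n=\frac{2^n}{n!}\cdot\frac{4n}{n+1}\Big(\frac{w^{n+4}}{x^2y^2}-(n+3)\frac{w^{n+2}}{xy}+\gamma_nw^n\Big).$$

Next, $S(x,y)$ equals $-2n/w$ plus a Laurent polynomial in which every exponent of $y$ is at most one. So, apart from monomials in which $x$ or $y$ has exponent at most one, the last two terms of \eqref{RS} contribute
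$$-\frac{2^n}{n!}\cdot\frac{4n}{n+1}\cdot\frac{x^{n+1}+y^{n+1}}{x+y}$$
in degree $n$. For even $j$ with $2\leq j\leq n-2$, the coefficient of $x^{n-j}y^j$ in \eqref{RS} is thus $\frac{2^n}{n!}\cdot\frac{4n}{n+1}\,c_j$. The sum over the four substitutions multiplies this by four and removes the odd $j$. Multiplying by $2(n-1)!\,N_h/16$ gives the result.
\end{proof}

The last ingredient is the pair of classical relations among the periods of a cusp form; compare \cite{KZ}.

\begin{proof}[Proof of Theorem \ref{T2}]
Let $n=2g-4$. By the assumption on $g$, there is a normalized cuspidal Hecke eigenform $f$ of weight $2g=n+4$ for $\mathrm{SL}_2(\mathbb Z)$. For a form $Q$ of degree $n+2$, put
$$\langle Q\rangle=\int_0^{i\infty}f(\tau)\,Q(\tau,1)\,d\tau .$$
The substitution $\tau\mapsto-1/\tau$ gives $\langle Q(-y,x)\rangle=-\langle Q(x,y)\rangle$. If $F$ is triply symmetric, then $f(\tau)F(\tau,1)\,d\tau$ is invariant under $\tau\mapsto-1/(\tau+1)$, which rotates the ideal triangle with vertices $0,-1,\infty$. Cauchy's theorem then gives $\langle F\rangle=0$. Since $F(x,-y)=F(-y,x)$, we conclude that
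\begin{equation}\label{per}
\langle F(x,y)-F(x,-y)\rangle=0\qquad\text{for every triply symmetric }F.
\end{equation}
If $[\J_g]$ were tautological, then applying $\varphi$ to the identity of Theorem \ref{T1}, and using \eqref{P} and \eqref{per}, would give $\langle xyP\rangle=0$. We show that this period is nonzero.

With $z=-x-y$, consider
$$F_0=\frac{x^{n+5}+y^{n+5}+z^{n+5}}{xyz}-(n+3)(x^{n+2}+y^{n+2}+z^{n+2})+\gamma_n\,xyz\,(x^{n-1}+y^{n-1}+z^{n-1}).$$
Since $n+5$ is odd, $F_0$ is a polynomial, and it is triply symmetric. For even $j$ with $2\leq j\leq n-2$, its three summands contribute
$$\binom{n+4}{j+2}-1,\qquad -(n+3)\binom{n+2}{j+1},\qquad \gamma_n\binom nj$$
to the coefficient of $x^{n+1-j}y^{j+1}$, for a total of $c_j$. For $j=0$ and $j=n$ the third summand contributes nothing, and the coefficient is
$$\binom{n+4}2-1-(n+3)(n+2)=-\binom{n+2}2 .$$
Proposition \ref{comp} can therefore be rewritten as
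$$\frac{n+1}{2^{n+1}N_h}\,xyP(x,y)=\frac{F_0(x,y)-F_0(x,-y)}2+\binom{n+2}2\big(x^{n+1}y+xy^{n+1}\big).$$
By \eqref{per}, $\langle xyP\rangle$ is a positive multiple of
$$\langle x^{n+1}y+xy^{n+1}\rangle=2\langle x^{n+1}y\rangle=2\,i^{\,n+2}\,\frac{(n+1)!}{(2\pi)^{n+2}}\,L(f,2g-2).$$
The Euler product of $L(f,s)$ converges absolutely for $\mathrm{Re}\,s>g+1$, and $2g-2>g+1$. So $L(f,2g-2)\neq0$, and $[\J_g]$ is not tautological in cohomology. The statement about the Chow ring follows by applying the cycle class map.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C3}]
Suppose that a section of $\mathcal V$ vanishes exactly on the Jacobian locus. This locus is irreducible of the expected codimension, so the top Chern class of $\mathcal V$ is a positive multiple of $[\J_g]$. But the Chern classes of $\mathcal V$ are polynomials in the $\lambda_i$, which contradicts Theorem \ref{T2}.
\end{proof}

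The first case, $g=6$, can be checked by hand. Here $h=4$ and $n=8$, and Proposition \ref{comp} gives $c_2=c_6=0$ and $c_4=216$. Thus $P=12288\,N_4\,x^4y^4$. On the other hand, for a curve $C$ of genus four, the map $\sum a_ip_i$ from $C^4$ to the Jacobian pulls the class of a point back to a class of degree $4!\prod a_i^2$. So $P=24\,x^4y^4\,\varepsilon(\kappa_1^2)$. Formula \eqref{kap} gives
$$\varepsilon(\kappa_1^2)=N_4\Big(\frac{7!}9-\frac{6!}{15}\Big)=512\,N_4,$$
and $24\cdot512=12288$, as required.

\section{Concluding remarks}

We end with some questions. There are no cusp forms of weight $14$, so our argument leaves one genus open.

\medskip
\noindent\textbf{Question.}\quad Is $[\J_7]$ tautological?
\medskip

The tautological part of $[\J_7]$, listed in \cite{C+}, has the prime $691$ in its denominators. This hints that the cusp form of weight $12$ is involved, perhaps through degenerations of higher torus rank.

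Modular forms of weight $2g$ also govern the Noether--Lefschetz cycles on $\A_g$, of which $\A_1\times\A_{g-1}$ is the simplest \cite{GGI}. It is natural to compare these cycles with the Torelli class. In genus six, the tautological parts of $[\J_6]$ and $[\A_1\times\A_5]$ are
$$768\lambda_1\lambda_2\lambda_3-2304\lambda_2\lambda_4+\frac{948096}{691}\lambda_1\lambda_5\qquad\text{and}\qquad\frac{2730}{691}\lambda_5$$
respectively \cite{Fa2,CMOP,C+}. A comparison of the periods attached to $[\J_6]$ and to $\lambda_1[\A_1\times\A_5]$, which we omit, suggests that their nontautological parts are in the ratio $80$. With this value the denominator cancels, since $948096-80\cdot2730=691\cdot1056$. This is evidence for the following identity, but not a proof of it.

\medskip
\noindent\textbf{Question.}\quad Is it true, in cohomology or in the Chow ring of $\A_6$, that
$$[\J_6]=768\lambda_1\lambda_2\lambda_3-2304\lambda_2\lambda_4+1056\lambda_1\lambda_5+80\,\lambda_1[\A_1\times\A_5]\,?$$
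More generally, for which $g$ does $[\J_g]$ lie in the ring generated by the $\lambda_i$ and the Noether--Lefschetz cycles?

\end{document}
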